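\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath,hyperref}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\sub}{\operatorname{Sub}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\saut}{\operatorname{SAut}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\alt}{\operatorname{Alt}}
\newcommand{\comm}{\operatorname{Comm}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{question}[defin]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}

\begin{document}

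\title[Compactly generated groups without IRS's or URS's]{Compactly generated groups with no invariant random subgroups and no uniformly recurrent subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are non-discrete compactly generated locally compact groups whose invariant random subgroups and uniformly recurrent subgroups are all trivial. Every non-abelian free pro-$p$ group of finite rank is an open subgroup of such a group.
\end{abstract}

\maketitle

\section{Introduction}

A second countable locally compact group $G$ acts by conjugation on the compact space $\sub(G)$ of its closed subgroups. An invariant probability measure for this action is called an \emph{invariant random subgroup} (IRS) \cite{AGV}, and a minimal closed invariant subset is called a \emph{uniformly recurrent subgroup} (URS) \cite{GW}. These objects record the stabilizers of probability measure preserving actions and of minimal actions on compact spaces. An IRS or a URS is \emph{trivial} if it is carried by the two fixed points $\{1\}$ and $G$. A closed subgroup is \emph{confined} if $\{1\}$ is not in the closure of its conjugacy class. Every element of a non-trivial URS is a proper confined subgroup.

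Le Boudec and Matte Bon constructed the first non-discrete groups whose IRS's and URS's are all trivial \cite{LBMB}. Their groups are ascending unions of proper open subgroups, and they left open the following two problems.

\begin{question}\label{q-irs}
Is there a non-discrete compactly generated group whose IRS's are all trivial?
\end{question}

\begin{question}\label{q-urs}
Is there a non-discrete compactly generated group whose URS's are all trivial?
\end{question}

Zheng answered Question \ref{q-irs} by proving that the Neretin groups have no non-trivial IRS's \cite{Zheng}. Caprace, Le Boudec and Matte Bon then showed that the Neretin groups have no relatively amenable confined subgroups \cite{CLM}. These groups nevertheless have a non-trivial URS, which comes from their action on the boundary of a tree. To the best of our knowledge, Question \ref{q-urs} has remained open. So has the weaker problem, also raised in \cite{LBMB}, of finding an example that is non-elementary in the sense of \cite{Wes}.

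We answer Question \ref{q-urs} positively, with groups that answer Question \ref{q-irs} at the same time.

\subsection*{Groups of commensurations}

Let $p$ be a prime and let $F$ be a free group of finite rank $d\ge 2$, with its pro-$p$ topology. The isomorphisms between open subgroups of $F$, two of them being identified when they agree on an open subgroup, form a group $\comm_p(F)$. For a free group $W$ of finite rank, let $\saut(W)$ be the group of automorphisms that have determinant $1$ on $W^{\ab}$. We set
\[
\Gamma=\big\langle \saut(W) \,:\, W\le F \text{ open, of rank at least } 3\big\rangle\le \comm_p(F).
\]
This group contains $F$ as a commensurated subgroup. Let $G$ be its completion with respect to the open subgroups of $F$. It is a totally disconnected locally compact group, and the closure $U$ of $F$ is an open subgroup of $G$ which is free pro-$p$ of rank $d$.

\begin{thm}\label{thm-main}
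For every prime $p$ and every $d\ge2$, the non-discrete group $G$ has the following properties:
\begin{enumerate}[label=(\roman*)]
\item\label{i-cg} $G$ is compactly generated;
\item\label{i-irs} every IRS of $G$ is a convex combination of $\delta_{\{1\}}$ and $\delta_G$;
\item\label{i-urs} no proper closed subgroup of $G$ is confined. In particular every URS of $G$ is trivial.
\end{enumerate}
\end{thm}

Hence every non-trivial ergodic probability measure preserving action of $G$ is essentially free, and every non-trivial minimal action of $G$ on a compact space is topologically free. No proper closed subgroup of $G$ is cocompact or has finite covolume. Moreover $G$ is topologically simple, and therefore non-elementary.

Statements \ref{i-irs} and \ref{i-urs} are both consequences of one estimate, which is uniform over all proper closed subgroups.

\begin{thm}\label{thm-uniform}
For every compact subset $P\subset G\setminus\{1\}$ and every $\eps>0$, there are $g_1,\dots,g_n\in\Gamma$ such that each closed subgroup $H\neq G$ meets $g_iPg_i^{-1}$ for at most $\eps n$ indices $i$.
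\end{thm}

The groups that we use come from the work of Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{BELRVW}, who proved that $\comm_p(F)$ and its completion have simple subgroups of index at most two. They left open whether a non-abelian free pro-$p$ group of finite rank can be an open subgroup of a compactly generated topologically simple group \cite[Question 1]{BELRVW}. This question goes back to \cite{BEW}, and is Problem 20.5.2 in \cite{CM}. Theorem \ref{thm-main} answers it for all $p$ and $d$.

As in \cite{LBMB} and \cite{Zheng}, we study a closed subgroup of $G$ through its traces on discrete subquotients. Here these are subgroups of $\out(W)$, for small open subgroups $W\le F$. They have many IRS's and URS's, so the argument has to be quantitative. We first replace $P$ by a set of elements that normalize an open subgroup $V\le F$ and act non-trivially on $V^{\ab}$. Next we pass to $W=V^\ell[V,V]$. The number of elements to be controlled is then polynomial in $\ell$, and each of them displaces one of two fixed copies of $\saut(F_\ell)$ in $\out(W)$. A commutator lemma with exponentially small error shows that a subgroup meeting many conjugates of this set contains many conjugates of one of these two copies. Finally we show that these conjugates generate $\saut(W)$.

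\subsection*{About the local structure}

The groups of \cite{LBMB} can be chosen locally isomorphic to any countable product of finite groups. This feature cannot be kept under compact generation: in a non-discrete compactly generated topologically simple totally disconnected group, no non-trivial element has an open centralizer \cite[Th.\ 4.8]{BEW}. We do not know whether the groups of Theorem \ref{thm-main} are compactly presented.

\subsection*{Organization}

Section \ref{s-prelim} fixes notation and states the results that we quote. Section \ref{s-random} contains three estimates on automorphism groups of free groups. Theorems \ref{thm-main} and \ref{thm-uniform} are proved in Section \ref{s-comm}. Section \ref{s-stat} gives an application to stationary measures.

\section{Preliminaries}\label{s-prelim}

The Chabauty topology on $\sub(G)$ is generated by the conditions of meeting a given open set and of avoiding a given compact set. The sets $\{H: H\cap P=\varnothing\}$, for $P\subset G\setminus\{1\}$ compact, form a basis of neighbourhoods of $\{1\}$. A \emph{random element} of a group always takes finitely many values.

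Let $W$ be a free group with a finite basis $B$, whose elements we call letters. For $x\in B$ and $u\in\langle B\setminus\{x\}\rangle$, consider the automorphisms
\[
\rho_{x,u}\colon x\mapsto xu,\qquad \lambda_{x,u}\colon x\mapsto ux,
\]
which fix the other letters. They are called \emph{transvections} when $u$ is a letter. Automorphisms are composed as functions, so that $\rho_{x,u}\rho_{x,v}=\rho_{x,uv}$ and $\lambda_{x,u}\lambda_{x,v}=\lambda_{x,vu}$. If $\phi\in\aut(W)$ fixes $x$ and preserves $\langle B\setminus\{x\}\rangle$, then it conjugates $\rho_{x,u}$ to $\rho_{x,\phi(u)}$ and $\lambda_{x,u}$ to $\lambda_{x,\phi(u)}$. In particular, for distinct letters $x,y,z$,
\begin{equation}\label{e-comm}
\rho_{x,z}=\rho_{x,y}^{-1}\,\rho_{y,z}\,\rho_{x,y}\,\rho_{y,z}^{-1},
\end{equation}
and likewise for $\lambda$.

For $Z\subset B$, we write $S_B(Z)$, or simply $S(Z)$, for the copy of $\saut(\langle Z\rangle)$ that fixes $B\setminus Z$ pointwise. It depends only on the two subgroups $\langle Z\rangle$ and $\langle B\setminus Z\rangle$.

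It is classical that $\saut(W)$ is generated by the transvections, and that these are all conjugate in $\saut(W)$ when $|B|\ge3$ (see \cite[\S 2]{BKP}). Together with \eqref{e-comm}, this gives the following.

\begin{lem}\label{l-basic}
\begin{enumerate}[label=(\roman*)]
\item\label{i-union} If $Z\cap Z'\ne\varnothing$, then $S(Z)$ and $S(Z')$ generate $S(Z\cup Z')$.
\item If $|B|\ge3$, then $\saut(W)$ is perfect and is normally generated by any transvection.
\item\label{i-alt} If $|B|\ge5$, then $\saut(W)$ is normally generated by $\alt(B)$.
\end{enumerate}
\end{lem}

We will often add one letter to $Z$ by means of the next lemma.

\begin{lem}\label{l-letter}
Let $Z\subset B$ with $|Z|\ge3$, let $z\in Z$ and $x\in B\setminus Z$, and let $u$ be a primitive element of $\langle Z\rangle$. Then $S(Z\cup\{x\})$ is generated by $S(Z)$, $\rho_{z,x}$ and either one of $\lambda_{x,u}$, $\rho_{x,u}$.
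\end{lem}

\begin{proof}
Replacing $x$ by $x^{-1}$ if necessary, we may assume that we are given $\lambda_{x,u}$. The group $S(Z)$ is transitive on the primitive elements of $\langle Z\rangle$, so we obtain $\lambda_{x,z}$. Conjugating $\rho_{z,x}$ by the inversion of $z$ and of another letter of $Z$, we obtain $\lambda_{z,x}^{-1}$. The product $\rho_{z,x}^{-1}\lambda_{x,z}\lambda_{z,x}^{-1}$ sends $(x,z)$ to $(z,x^{-1})$. It conjugates $S(Z)$ to $S((Z\setminus\{z\})\cup\{x\})$, and Lemma \ref{l-basic}\ref{i-union} applies.
\end{proof}

We use two substantial results. The first is due to Baumeister, Kielak and Pierro, and the second to Bridson and Wade.

\begin{thm}[{\cite[\S1 and \S3]{BKP}}]\label{t-BKP}
For all large enough $r$, every proper subgroup of $\saut(F_r)$ has index at least $2^{r/2}$.
\end{thm}

\begin{thm}[{\cite[Th.\ A]{BW}}]\label{t-BW}
For $r\ge3$, every isomorphism between finite index subgroups of $\aut(F_r)$ is the restriction of the conjugation by an element of $\aut(F_r)$.
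\end{thm}

We also need some classical facts. Let $V$ be a non-abelian free group of finite rank $n$, and let $\ol V$ be its pro-$p$ completion. The centre of $\ol V$ is trivial.

\begin{lem}\label{l-classical}
\begin{enumerate}[label=(\roman*)]
\item\label{i-inner} An automorphism of $V$ that induces an inner automorphism of $\ol V$ is inner.
\item\label{i-homology} Let $W$ be a normal subgroup of $V$ of $p$-power index. Then $V/W$ acts faithfully on $W^{\ab}$. If $W\le V^p[V,V]$, it acts with determinant $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Two elements of $V$ that are conjugate in $\ol V$ are conjugate in $V$ \cite[Prop.\ I.4.8]{LS}, and an automorphism of $V$ that preserves every conjugacy class is inner \cite[Lem.\ 1]{Gro}. This proves \ref{i-inner}.

By a theorem of Gasch\"utz \cite{Gas}, the $V/W$-module $W^{\ab}\otimes\Q$ is isomorphic to $\Q\oplus\Q[V/W]^{n-1}$. This implies \ref{i-homology}, because a non-cyclic finite $p$-group acts on itself by even permutations.
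\end{proof}

\section{Random conjugates in automorphism groups of free groups}\label{s-random}

\subsection{A commutator lemma}

The following statement is a quantitative relative of the commutator lemmas for confined subgroups \cite{LBMB-comm} and for IRS's (see \cite{Zheng}). The count at the end of the proof is the one classically used to bound the number of involutions in a finite group.

\begin{prop}\label{p-commutator}
For all large enough $r$, the group $S=\saut(F_r)$ has a random element $b$ with the following property. Let $L$ be a group containing $S$, let $g\in L$ be such that $S$ commutes with $g^{-1}Sg$, and let $H\le L$ be a subgroup that does not contain $S$. Then
\[
\Prob(bgb^{-1}\in H)\le 2^{1-r/2}.
\]
\end{prop}

\begin{proof}
Let $\sigma$ be the uniform measure on a finite symmetric generating set of $S$ containing $1$. For $M\le S$, put $f_k(M)=\max_{s\in S}\sigma^{*k}(Ms)$. This is the largest $k$-step transition probability from the base point for a lazy symmetric random walk on $M\backslash S$, so it decreases to $1/[S:M]$ as $k\to\infty$. Each $f_k$ is locally constant on the space of proper subgroups of $S$, which is compact because $S$ is finitely generated. By Theorem \ref{t-BKP}, there is therefore $k$ such that $f_k(M)\le2^{1-r/2}$ for all $M\ne S$.

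Let $\Phi=\alt(r)\le S$. Let $b$ be the product of an element of law $\sigma^{*k}$ and, on its right, an independent uniform element of $\Phi$. Then $b$ lies in any given coset $Ms$ of a proper subgroup with probability at most $2^{1-r/2}$, and its law is uniform on each coset $s\Phi$.

Write $s'=g^{-1}sg$ and $S'=g^{-1}Sg$. Since $S$ has trivial centre, $SS'=S\times S'$. Let $T=\{s\in S: sgs^{-1}\in H\}$. For $s,t\in T$ we have
\begin{equation}\label{e-pair}
(sgs^{-1})^{-1}(tgt^{-1})=st^{-1}\cdot(s^{-1}t)'\in H.
\end{equation}
Let $M$ be the projection of $H\cap (S\times S')$ to $S$. By \eqref{e-pair}, the set $T$ lies in a single right coset of $M$. So we are done if $M\ne S$.

Suppose that $M=S$. Then $H\cap S$ is a proper normal subgroup of $S$. By Lemma \ref{l-basic}\ref{i-alt} and the simplicity of $\Phi$, it meets every conjugate of $\Phi$ trivially. Fix $s\in S$ and let $T_s=\{\phi\in\Phi:s\phi\in T\}$. If $\phi$ and $\phi\xi$ both belong to $T_s$, then \eqref{e-pair} gives
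\[
s\,\phi\xi^{-1}\phi^{-1}s^{-1}\cdot\xi'\in H.
\]
As $H\cap s\Phi s^{-1}=\{1\}$, the element $\phi\xi^{-1}\phi^{-1}$ is determined by $\xi$. So for each $\xi\in\Phi$ there are at most $|C_\Phi(\xi)|$ such elements $\phi$. The group $\Phi$ has at most $2^r$ conjugacy classes, whence
\[
|T_s|^2\le\sum_{\xi\in\Phi}|C_\Phi(\xi)|\le 2^r|\Phi|.
\]
It follows that $\Prob(b\in T)\le (2^{r+1}/r!)^{1/2}$, which is less than $2^{1-r/2}$ for large $r$.
\end{proof}

\subsection{Subgroups supported on free factors}

In this paragraph $W$ is a free group with a finite basis $B$, and $Q=\saut(W)$.

\begin{lem}\label{l-one-block}
For every $Z\subset B$ with $|Z|\ge3$, there is a random element $c$ of $Q$ such that
\[
\Prob\big(cS(Z)c^{-1}\le M\big)\le 2^{3-|Z|}\quad\text{for every proper subgroup } M<Q.
\]
\end{lem}

\begin{proof}
For $\Sigma\le Q$, set $e(\Sigma)=\inf_c\sup_{M\ne Q}\Prob(c\Sigma c^{-1}\le M)$. Thus $e(Q)=0$. Suppose that $g_1,\dots,g_m\in Q$ are such that any two of the groups $g_i\Sigma g_i^{-1}$ generate a group containing $\Sigma'$. A subgroup that does not contain $\Sigma'$ then contains $g_i\Sigma g_i^{-1}$ for at most one $i$. Multiplying a random element on the right by an independent uniformly chosen $g_i$, we see that
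\begin{equation}\label{e-step}
e(\Sigma)\le e(\Sigma')+1/m.
\end{equation}

Assume that $Z\neq B$. Fix $z\in Z$ and $x\in B\setminus Z$, and let $\Sigma=\langle S(Z),\rho_{z,x}\rangle$. We apply \eqref{e-step} twice, to families indexed by the $m=2^{|Z|-1}$ subsets $I\subset Z\setminus\{z\}$.

First let $\alpha_I=\prod_{y\in I}\rho_{y,x}\in\Sigma$. Given $I\ne J$, choose $y\in I\triangle J$ and put $\alpha=\alpha_I^{-1}\alpha_J$. Then $\alpha\rho_{z,y}\alpha^{-1}=\rho_{z,y}\rho_{z,x}^{\pm1}$, so $S(Z)$ and $\alpha S(Z)\alpha^{-1}$ generate $\Sigma$. Conjugating by $\alpha_I$, we find that $\alpha_IS(Z)\alpha_I^{-1}$ and $\alpha_JS(Z)\alpha_J^{-1}$ generate $\Sigma$.

Next let $u_I$ be the product of the letters of $I$ in some order, and let $\beta_I=\lambda_{x,u_I}$. For $I\ne J$, the element $\beta=\beta_I^{-1}\beta_J$ equals $\lambda_{x,u}$ with $u=u_Ju_I^{-1}$. A letter $y\in I\triangle J$ occurs exactly once in $u$, so $(Z\setminus\{y\})\cup\{u\}$ is a basis of $\langle Z\rangle$. Hence there is $\phi\in S(Z)$ with $\phi(u)=uz$, and then $(\beta\phi\beta^{-1})\phi^{-1}=\lambda_{x,z}^{-1}$. By Lemma \ref{l-letter}, the groups $\Sigma$ and $\beta\Sigma\beta^{-1}$ generate $S(Z\cup\{x\})$. So do $\beta_I\Sigma\beta_I^{-1}$ and $\beta_J\Sigma\beta_J^{-1}$.

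We have shown that $e(S(Z))\le e(S(Z\cup\{x\}))+2^{2-|Z|}$. Adding the letters of $B\setminus Z$ one at a time gives $e(S(Z))<2^{3-|Z|}$.
\end{proof}

For confined subgroups we need a single random element that works for two free factors at once.

\begin{prop}\label{p-two-blocks}
For every $\eps>0$ there is $r_0$ with the following property. If $Z_1,Z_2\subset B$ are disjoint and have at least $r_0$ elements each, there is a random element $c$ of $Q$ such that
\[
\Prob\big(cS(Z_1)c^{-1}\le M\ \text{ or }\ cS(Z_2)c^{-1}\le M\big)\le\eps
\]
for every proper subgroup $M<Q$.
\end{prop}

\begin{proof}
Choose $k\ge3$ and $m$ with $2^{3-k}+2/m\le\eps$, and let $r_0=2km$. Since $|B|\ge 4km$, we can select in $B$ a set $X$ of $k$ letters, two letters $y_1,y_2$, and sets $E_j=\{e_{x,j},f_{x,j}:x\in X\}$ for $1\le j\le m$, all these letters being distinct.

Let $B_j$ be obtained from $B$ by replacing, for each $x\in X$, the three letters $x$, $e=e_{x,j}$, $f=f_{x,j}$ by
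\[
u_{x,j}=xf^{-1},\qquad v_{x,j}=e^{-1}x,\qquad w_{x,j}=e^{-1}xf^{-1}.
\]
This is again a basis, since (omitting indices)
\begin{equation}\label{e-basis}
x=uw^{-1}v,\qquad e=uw^{-1},\qquad f=w^{-1}v.
\end{equation}
The sets
\[
Z_{1,j}=\{y_1\}\cup\{u_{x,j}:x\in X\}\cup\bigcup_{i>j}E_i,\qquad
Z_{2,j}=\{y_2\}\cup\{v_{x,j}:x\in X\}\cup\bigcup_{i<j}E_i
\]
are disjoint subsets of $B_j$ with at most $r_0$ elements each. Using a bijection $B\to B_j$, and inverting a letter if necessary, we find $g_j\in Q$ such that
\[
g_jS(Z_1)g_j^{-1}\ge S_{B_j}(Z_{1,j})\quad\text{and}\quad g_jS(Z_2)g_j^{-1}\ge S_{B_j}(Z_{2,j}).
\]

Let $i<j$. The group $S_{B_i}(Z_{1,i})$ contains $S_{B_i}(\{y_1\}\cup E_j)=S_B(\{y_1\}\cup E_j)$. For $x\in X$, the group $S_{B_j}(Z_{1,j})$ contains the transvections $y_1\mapsto y_1u_{x,j}$ and $u_{x,j}\mapsto y_1u_{x,j}$ of the basis $B_j$. By \eqref{e-basis}, in the basis $B$ these are
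\[
\rho_{y_1,x}\,\rho_{y_1,f_{x,j}}^{-1}\quad\text{and}\quad\lambda_{x,y_1}\,\lambda_{e_{x,j},y_1}.
\]
By Lemma \ref{l-letter}, the group generated by $S_{B_i}(Z_{1,i})$ and $S_{B_j}(Z_{1,j})$ contains $S_B(\{x,y_1\}\cup E_j)$ for every $x\in X$. It therefore contains $S_B(X)$.

Similarly $S_{B_j}(Z_{2,j})$ contains $S_B(\{y_2\}\cup E_i)$, while $S_{B_i}(Z_{2,i})$ contains the transvections $y_2\mapsto y_2v_{x,i}$ and $v_{x,i}\mapsto v_{x,i}y_2$ of the basis $B_i$. These are
\[
\rho_{y_2,e_{x,i}}^{-1}\,\rho_{y_2,x}\quad\text{and}\quad\rho_{x,y_2}\,\rho_{f_{x,i},y_2},
\]
so these two groups also generate a group containing $S_B(X)$.

Consequently, if a subgroup does not contain $S_B(X)$, there are at most two indices $j$ for which it contains $g_jS(Z_1)g_j^{-1}$ or $g_jS(Z_2)g_j^{-1}$. It remains to take $c=c_0g_j$, where $c_0$ is given by Lemma \ref{l-one-block} for the set $X$, and $j$ is uniform and independent of $c_0$.
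\end{proof}

\subsection{Displacement in abelian covers}

We now produce the commutation needed in Proposition \ref{p-commutator}. Below, $V$ is identified with its group of inner automorphisms.

\begin{prop}\label{p-displacement}
Let $V$ be a free group of finite rank $n\ge2$, and let $q_1,\dots,q_s\in\aut(V)$ act non-trivially on $V^{\ab}$. For all large enough $\ell$, the group $W=V^\ell[V,V]$ has a basis $B$ with two disjoint subsets $Z_1,Z_2$ of size $\ell$ satisfying the following. For every $g\in\bigcup_jVq_j$, there is $i\in\{1,2\}$ such that $S(Z_i)$ and $gS(Z_i)g^{-1}$ commute in $\out(W)$.
\end{prop}

\begin{proof}
Fix a basis of $V$. Let $\mathcal G$ be the corresponding Cayley graph of $V/W=(\Z/\ell\Z)^n$, and let $\Pi$ be the groupoid of reduced edge paths in $\mathcal G$. We write $(\xi,w)$ for the path that starts at the vertex $\xi$ and is labelled by $w\in V$. The loops at $0$ form the group $W$, so there is a natural homomorphism $\aut(\Pi)\to\out(W)$.

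Say that an automorphism of $\Pi$ is \emph{supported} in a subgraph $\K$ if it fixes all vertices and all edges outside $\K$, and sends the edges of $\K$ to paths in $\K$. Automorphisms supported in disjoint subgraphs commute.

Let $A_j\ne I$ be the matrix of $q_j$ on $V^{\ab}=\Z^n$. Choose a non-zero $\zeta\in\Z^n$ such that $(A_j-I)\zeta\ne0$ for all $j$. Put $D=\lfloor\ell^{2/3}\rfloor$, and consider the vertices $\xi_1=0$ and $\xi_2=D\zeta$. For large $\ell$, the vertices $\xi_2$ and $(A_j-I)\xi_2$ are all at distance at least $D$ from $0$.

Let $t=\lceil\sqrt\ell\,\rceil$, and let $\K_i$ be the square grid spanned by $\xi_i+\{0,\dots,t\}^2\times\{0\}^{n-2}$. It is a connected graph with first Betti number $t^2\ge\ell$, contained in the ball of radius $2t$ around $\xi_i$. For large $\ell$ the two grids are disjoint. Choose a spanning tree $\mathcal T$ of $\mathcal G$ that contains a spanning tree of each grid. The edges outside $\mathcal T$ index a basis $B$ of $W$. Let $Z_i$ consist of $\ell$ of these edges lying in $\K_i$.

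An element of $S(Z_i)$ extends to an automorphism of $\Pi$ that fixes $\mathcal T$. This extension fixes the edges outside $Z_i$. It sends an edge of $Z_i$ to a concatenation of edges of $Z_i$ and of geodesics of $\mathcal T$ between vertices of $\K_i$. So it is supported in $\K_i$.

Now let $g=vq_j$ with $v\in V$. Put $\theta(\xi)=A_j\xi+\bar v$, where $\bar v$ is the image of $v$ in $V/W$. The formula
\[
\tilde g(\xi,w)=(\theta(\xi),q_j(w))
\]
defines an automorphism of $\Pi$ that induces the class of $g$ in $\out(W)$. Both $\tilde g$ and $\tilde g^{-1}$ send edges to paths of length at most $R$, where $R$ depends only on $q_1,\dots,q_s$.

Let $\phi$ be supported in $\K_i$, and let $e$ be an edge. If the path $\tilde g^{-1}(e)$ avoids $\K_i$, then $\tilde g\phi\tilde g^{-1}$ fixes $e$. Otherwise $\tilde g^{-1}(e)$ and $\phi\tilde g^{-1}(e)$ lie within distance $2t+R$ of $\xi_i$, so $e$ and $\tilde g\phi\tilde g^{-1}(e)$ lie within distance $R(2t+R+1)$ of $\theta(\xi_i)$. Thus $\tilde g\phi\tilde g^{-1}$ is supported in a ball of radius $O(\sqrt\ell)$ around $\theta(\xi_i)$.

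Finally,
\[
(\theta(\xi_2)-\xi_2)-(\theta(\xi_1)-\xi_1)=(A_j-I)\xi_2,
\]
so $\theta$ moves one of the two vertices $\xi_i$ by at least $D/2$. For this $i$ the ball above is disjoint from $\K_i$, as soon as $\ell$ exceeds a bound that does not depend on $g$.
\end{proof}

\section{Groups of commensurations}\label{s-comm}

From now on $p$, $F$, $\Gamma$, $U$ and $G$ are as in the introduction. The topology induced on an open subgroup $W\le F$ is its own pro-$p$ topology. Roots are unique in $F$, so two elements of $\comm_p(F)$ that agree on a finite index subgroup are equal. We view $F$ as a subgroup of $\comm_p(F)$ through inner automorphisms. Then $\aut(W)$ is identified with the normalizer of $W$ in $\comm_p(F)$. By Lemma \ref{l-classical}\ref{i-homology},
\begin{equation}\label{e-F}
F\le\saut(W)\quad\text{whenever $W\le F^p[F,F]$ is open and normal in $F$.}
\end{equation}
In particular $F\le\Gamma$.

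\subsection{Discrete groups of commensurations}

We use the following notation in this paragraph. Let $V\le F$ be an open subgroup with basis $\{x\}\sqcup C$, and let $W$ be the kernel of the homomorphism $V\to\Z/p\Z$ that sends $x$ to $1$ and $C$ to $0$. Then $W$ has the basis
\[
B=\{x^p\}\sqcup B',\qquad B'=\{c_i=x^icx^{-i}: c\in C,\ 0\le i<p\},
\]
which contains $C$. The symbols $\rho$, $\lambda$ and $S(\cdot)$ refer to the basis $B$.

\begin{lem}\label{l-descent}
If $Y\subset C$ has at least three elements, then the subgroup $J$ of $\Gamma$ generated by $\saut(V)$ and $S(Y)$ contains $\saut(W)$.
\end{lem}

\begin{proof}
Each automorphism of $V$ used below fixes the letters of $\{x\}\sqcup C$ that are not mentioned, belongs to $\saut(V)$, and preserves $W$.

The signed permutations of $C$ of determinant $1$ conjugate $S(Y)$ to all the groups $S(Y')$ with $Y'\subset C$ and $|Y'|=|Y|$. So $S(C)\le J$ by Lemma \ref{l-basic}\ref{i-union}. For $c\in C$ and $0<i<p$, the automorphism $c\mapsto x^icx^{-i}$ of $V$ sends $c_j$ to $c_{i+j}$ or to $x^pc_{i+j-p}x^{-p}$, and fixes the other letters of $B$. It therefore conjugates $S(C)$ to $S((C\setminus\{c\})\cup\{c_i\})$. Hence $S(B')\le J$.

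It remains to add the letter $x^p$. Let $y,z\in C$ be distinct. The automorphism $z\mapsto zx^p$ of $V$ sends each $z_i$ to $z_ix^p$, so it conjugates $\rho_{y,z}$ to $\rho_{y,z}\rho_{y,x^p}$. Thus $\rho_{y,x^p}\in J$.

Next let $g$ be the automorphism $x\mapsto zx$ of $V$, and put $u_i=z_0\cdots z_{i-1}$. Then $g(x^i)=u_ix^i$, so
\[
g(x^p)=u_px^p,\qquad g(c_i)=u_ic_iu_i^{-1}.
\]
Since $u_i$ involves only letters of index less than $i$, the second formula defines an element $h\in S(B')$. We have $gh^{-1}=\lambda_{x^p,u_p}\in J$, and $u_p$ is primitive in $\langle B'\rangle$. Lemma \ref{l-letter} concludes the proof.
\end{proof}

\begin{prop}\label{p-fg}
The group $\Gamma$ is finitely generated.
\end{prop}

\begin{proof}
There are finitely many open subgroups of any given index, and each group $\saut(W)$ is finitely generated. So it suffices to prove that if $[F:W]\ge p^4$, then $\saut(W)\le\langle\saut(V),\saut(V')\rangle$ for two open subgroups $V,V'$ of index $[F:W]/p$.

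Choose open subgroups $W<V<E$, each of index $p$ in the next. The rank of $E$ is at least $1+p^2\ge5$. Choose a basis $\{x,x'\}\sqcup Y$ of $E$ such that $V$ is the kernel of the exponent sum of $x'$ modulo $p$. Let $V'$ be the kernel of the exponent sum of $x$ modulo $p$. The group $\saut(V)$ is transitive on the open subgroups of index $p$ in $V$, so we may assume that $W=V\cap V'$.

The group $V$ has the basis $\{x\}\sqcup C$, where $C$ consists of
\[
x'^{\,p},\qquad x'^{\,j}xx'^{-j}x^{-1}\quad(0<j<p),\qquad x'^{\,j}yx'^{-j}\quad(y\in Y,\ 0\le j<p).
\]
As $C\subset W$, we are in the setting of Lemma \ref{l-descent}. Put $E_0=\langle x,x'\rangle$. The basis $B$ of $W$ consists of elements of $W\cap E_0$ and of the $p^2$ copies $Y_{i,j}=(x^ix'^{\,j})Y(x^ix'^{\,j})^{-1}$ of $Y$, where $0\le i,j<p$.

Let $a,a'\in\saut(\langle Y\rangle)$. Extend $a$ to an element of $\saut(V)$ that fixes $V\cap E_0$ and the sets $x'^{\,j}Yx'^{-j}$, $0<j<p$, pointwise. Symmetrically, extend $a'$ to an element of $\saut(V')$ that fixes $V'\cap E_0$ and the sets $x^iYx^{-i}$, $0<i<p$, pointwise. Both extensions preserve $W$ and fix $W\cap E_0$. The first acts as $a$ on $\langle Y_{i,j}\rangle$ if $j=0$, and trivially otherwise. Writing $x^ix'^{\,j}=(x^ix'^{\,j}x^{-i})x^i$, we see that the second acts as $a'$ on $\langle Y_{i,j}\rangle$ if $i=0$, and trivially otherwise.

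Their commutator is therefore the element $[a,a']$ of $S(Y)$. Since $|Y|\ge3$, the group $S(Y)$ is perfect, so $S(Y)\le\langle\saut(V),\saut(V')\rangle$. Now apply Lemma \ref{l-descent}.
\end{proof}

\begin{lem}\label{l-normal}
The group $\Gamma$ is normally generated by $F$.
\end{lem}

\begin{proof}
Let $N$ be the normal closure of $F$, and let $V$ be an open subgroup of rank at least $3$. Choose $x,C,W,B$ as at the beginning of this paragraph, and distinct $y,z\in C$. Modulo $N$, the transvection $\rho_{y_0,z_0}$ equals $x\rho_{y_0,z_0}x^{-1}=\rho_{y_1,z_1}$, which commutes with $\rho_{z_0,x^p}$. By \eqref{e-comm} we get $\rho_{y_0,x^p}\in N$, so $\saut(W)\le N$. In particular $N$ contains $\prod_i\rho_{y_i,z_i}$, which is the transvection $y\mapsto yz$ of $V$. Hence $\saut(V)\le N$.
\end{proof}

\subsection{Locally compact groups of commensurations}

The open subgroups of $F$ form a basis of identity neighbourhoods for a Hausdorff group topology on $\Gamma$, and $G$ is the corresponding completion. For $W\le F$ open, the closure $\ol W$ is a compact open subgroup of $G$, isomorphic to the pro-$p$ completion of $W$. We have $G=\Gamma\ol W$ and $\Gamma\cap\ol W=W$. Since $\Gamma$ is countable and $F$ has infinite index in it, $G$ is second countable and not compact.

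Our first step replaces an arbitrary compact set by one to which Proposition \ref{p-displacement} applies. The last paragraph of the proof uses an observation that appears, for mapping class groups, in \cite{Kob}.

\begin{prop}\label{p-reduction}
Let $P\subset G\setminus\{1\}$ be compact, let $\eps>0$, and let $O\le F$ be open. There are an open normal subgroup $V$ of $F$ contained in $O$, elements $q_1,\dots,q_s\in\Gamma\cap\aut(V)$ acting non-trivially on $V^{\ab}$, and a random element $a$ of $\Gamma$ such that
\[
\Prob(H\cap aPa^{-1}\ne\varnothing)\le\eps
\]
for every subgroup $H\le G$ that is disjoint from $\bigcup_j\ol Vq_j$.
\end{prop}

\begin{proof}
Choose an open normal subgroup $V_0$ of $F$, of rank at least $3$, with $V_0\le O$ and $P\cap\ol{V_0}=\varnothing$. Cover $P$ by cosets $\gamma_1\ol{V_0},\dots,\gamma_k\ol{V_0}$, with $\gamma_j\in\Gamma\setminus V_0$. Let $V_1$ be an open characteristic subgroup of $V_0$ such that $\gamma_jV_1\gamma_j^{-1}\le V_0$ for all $j$. Let $A$ be the finite index subgroup of $\saut(V_0)$ that normalizes all the groups $\gamma_jV_1\gamma_j^{-1}$. Then $\aut(V_0)$ and all the groups $\gamma_j^{-1}A\gamma_j$ normalize $V_1$.

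The group $A$ acts on $\Gamma/V_0$ by conjugation. Let $A_j$ be the stabilizer of $\gamma_jV_0$. We claim that if $A_j$ has finite index in $A$, then $\gamma_j\in\aut(V_0)$. Indeed, $\gamma_j^{-1}\alpha\gamma_j\in V_0\alpha$ for every $\alpha\in A_j$. So $\gamma_j^{-1}A_j\gamma_j$ is a subgroup of $\aut(V_0)$ whose image in $\out(V_0)$ has finite index. It also contains a finite index subgroup of $V_0$, because $\gamma_j$ commensurates $V_0$. It therefore has finite index in $\aut(V_0)$. By Theorem \ref{t-BW}, conjugation by $\gamma_j^{-1}$ agrees on $A_j$ with conjugation by some element of $\aut(V_0)$. These two commensurations agree on the finite index subgroup $A_j\cap V_0$ of $F$, so they are equal. This proves the claim.

Fix $m\ge k/\eps$. A group is never a finite union of cosets of subgroups of infinite index \cite{Neu}. So we can choose successively $a_1,\dots,a_m\in A$ that lie in pairwise distinct left cosets of each $A_j$ of infinite index. Put $P_{i,j}=a_i\gamma_ja_i^{-1}\ol{V_0}$. Let $P'$ be the union of the following sets:
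\begin{itemize}
\item the sets $P_{i,j}$, for those $j$ such that $A_j$ has finite index;
\item the sets
\[
P_{i,j}^{-1}P_{i',j}=\ol{V_0}\;a_i\,(\gamma_j^{-1}a_i^{-1}a_{i'}\gamma_j)\,a_{i'}^{-1}\;\ol{V_0}\qquad(i\ne i'),
\]
for the other $j$.
\end{itemize}
The set $P'$ is compact and is contained in the normalizer $N$ of $\ol{V_1}$ in $G$. It does not contain $1$, because $\gamma_j\notin V_0$ in the first case and $P_{i,j}\neq P_{i',j}$ in the second. A subgroup that is disjoint from $P'$ meets, for each $j$, at most one of $P_{1,j},\dots,P_{m,j}$. So it meets $a_iPa_i^{-1}$ for at most $k$ indices $i$. We let $a=a_i$ with $i$ uniform.

It remains to cover $P'$ by suitable cosets. The group $N=(\Gamma\cap\aut(V_1))\ol{V_1}$ acts faithfully on $\ol{V_1}$, by Lemma \ref{l-classical}\ref{i-inner} and the triviality of the centre of $\ol{V_1}$. By compactness of $P'$, there is an open characteristic subgroup $V$ of $V_1$ such that no element of $P'$ acts trivially on $\ol{V_1}/\ol V=V_1/V$. Note that $V$ is normal in $F$. Cover $P'$ by cosets $\ol Vq_1,\dots,\ol Vq_s$, where $q_j\in\Gamma\cap\aut(V_1)$ acts non-trivially on $V_1/V$. If $q_j$ acted trivially on $V^{\ab}$, then $w$ and $q_jwq_j^{-1}$ would act in the same way on $V^{\ab}$ for every $w\in V_1$. By Lemma \ref{l-classical}\ref{i-homology} they would be equal modulo $V$, a contradiction.
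\end{proof}

We now combine this with the estimates of Section \ref{s-random}.

\begin{prop}\label{p-key}
Let $P\subset G\setminus\{1\}$ be compact, let $\eps>0$, and let $O\le F$ be open. There is a random element $g$ of $\Gamma$ such that
\[
\Prob(H\cap gPg^{-1}\ne\varnothing)\le3\eps
\]
for every subgroup $H\le G$ with $U\not\subset H\ol O$.
\end{prop}

\begin{proof}
We may assume that $O\le F^p[F,F]$. Let $V$, $q_1,\dots,q_s$ and $a$ be given by Proposition \ref{p-reduction}, and let $n$ be the rank of $V$. Choose a power $\ell$ of $p$ which is large enough for Propositions \ref{p-commutator} and \ref{p-displacement}, which exceeds the constant $r_0$ of Proposition \ref{p-two-blocks}, and which satisfies
\begin{equation}\label{e-ell}
s\,\ell^n\,2^{1-\ell/2}\le\eps.
\end{equation}
The group $W=V^\ell[V,V]$ is open and normal in $F$. Let $B,Z_1,Z_2$ be given by Proposition \ref{p-displacement}. Each $S(Z_i)$ fixes two letters, so it embeds in $\out(W)$. Let $b_i\in S(Z_i)$ be given by Proposition \ref{p-commutator} and $c\in\saut(W)$ by Proposition \ref{p-two-blocks}. We take $a,b_1,b_2,c$ independent, and put
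\[
b=b_1b_2=b_2b_1,\qquad g=cba.
\]

For a subgroup $H\le G$, let
\[
H_W=\{\gamma\in\Gamma\cap\aut(W):\gamma\ol W\cap H\ne\varnothing\}.
\]
This is a subgroup of $\aut(W)$ containing $W$, and $H\mapsto H_W$ commutes with conjugation by $\saut(W)$. It is the trace on $\Gamma$ of the trunc-saturation of $H$ in the sense of \cite{LBMB}.

Assume that $U\not\subset H\ol O$. Since $U=F\ol W$, the group $H_W$ does not contain $F$. By \eqref{e-F}, it does not contain $\saut(W)$. So with probability at least $1-\eps$, the subgroup $K=c^{-1}Hc$ is such that $K_W$ contains neither $S(Z_1)$ nor $S(Z_2)$. Condition on such a value of $c$.

The set $\bigcup_j\ol Vq_j$ is a union of at most $s\ell^n$ cosets $\gamma\ol W$, with $\gamma\in\bigcup_jVq_j$. Fix one of them. By Proposition \ref{p-displacement}, we may assume by symmetry that $S(Z_1)$ commutes with $\gamma^{-1}S(Z_1)\gamma$ in $\out(W)$. Since $b_2$ centralizes $S(Z_1)$, the group $b_2^{-1}K_Wb_2$ never contains $S(Z_1)$. Condition on $b_2$ and apply Proposition \ref{p-commutator} to the image of this group in $L=\out(W)$. We obtain
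\[
\Prob(b^{-1}Kb\cap\gamma\ol W\ne\varnothing)=\Prob(b_1\gamma b_1^{-1}\in b_2^{-1}K_Wb_2)\le2^{1-\ell/2}.
\]
By \eqref{e-ell}, the group $b^{-1}Kb$ is disjoint from $\bigcup_j\ol Vq_j$ with probability at least $1-\eps$. When this happens, it meets $aPa^{-1}$ with probability at most $\eps$. The statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uniform}]
Apply Proposition \ref{p-key} to an increasing sequence of compact open sets with union $G\setminus\{1\}$, to a sequence $\eps_k\to0$, and to a decreasing basis $(O_k)$ of open subgroups of $F$. A closed subgroup $H$ is the intersection of the sets $H\ol{O_k}$. We therefore obtain random elements $h_k$ of $\Gamma$ such that
\begin{equation}\label{e-contract}
h_k^{-1}Hh_k\to\{1\}\ \text{ in probability, for every $H\in\sub(G)$ with $U\not\le H$.}
\end{equation}
By Lemma \ref{l-normal}, every closed subgroup $H\ne G$ has a $\Gamma$-conjugate that does not contain $U$. So \eqref{e-contract} already shows that no proper closed subgroup is confined.

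We next check that $G$ is an isolated point of $\sub(G)$. By Proposition \ref{p-fg}, the group $\Gamma$ has a finite symmetric generating set $\Sigma$. The subgroups $H$ that meet each of the finitely many left cosets of $U$ in $U\Sigma U$ form a neighbourhood of $G$. Such a subgroup satisfies $HU\Sigma U\subset HU$, so $HU=G$. It is thus non-trivial and has a compact conjugacy class. Hence it is confined, and equals $G$.

The space $\X=\sub(G)\setminus\{G\}$ is therefore compact. Enlarging $P$, we may assume that it is compact and open. The indicator function $f$ of $\{H\in\X:H\cap P\ne\varnothing\}$ is then continuous. It is enough to find a convex combination of $\Gamma$-translates of $f$ that is smaller than $\eps$ everywhere on $\X$, since its coefficients can then be taken rational.

Suppose that there is none. By the Hahn--Banach theorem, the set
\[
\mathcal C=\Big\{\mu\text{ a probability measure on }\X:\ \int f\,d(\gamma\mu)\ge\eps\text{ for all }\gamma\in\Gamma\Big\}
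\]
is non-empty. It is compact, convex and $\Gamma$-invariant, and it does not contain $\delta_{\{1\}}$. The mass at $\{1\}$ is an upper semicontinuous function on $\mathcal C$, so it attains its maximum at some $\mu$. The set $\{H\in\X:H\ne\{1\},\ U\not\le H\}$ has countably many $\Gamma$-translates, and they cover all non-trivial elements of $\X$. After translating $\mu$, we may thus assume that this set has positive measure.

Let $\mu_k\in\mathcal C$ be the law of $h_k^{-1}Hh_k$, where $H$ has law $\mu$ and is independent of $h_k$. By \eqref{e-contract}, any cluster point of $(\mu_k)$ gives $\{1\}$ a mass of at least $\mu\{H:U\not\le H\}$. This exceeds the mass of $\mu$ at $\{1\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Statement \ref{i-cg} follows from Proposition \ref{p-fg}, since $G=\Gamma U$. Let $\mu$ be an IRS of $G$. Averaging over the elements $g_1,\dots,g_n$ of Theorem \ref{thm-uniform} gives
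\[
\mu\{H\ne G:H\cap P\ne\varnothing\}\le\eps
\]
for every compact $P\subset G\setminus\{1\}$ and every $\eps>0$. As $G\setminus\{1\}$ is $\sigma$-compact, this proves \ref{i-irs}. Taking $\eps<1$ in Theorem \ref{thm-uniform} shows that every proper closed subgroup has a conjugate disjoint from $P$, which is \ref{i-urs}.
\end{proof}

\section{Stationary random subgroups}\label{s-stat}

The uniformity in Theorem \ref{thm-uniform} allows us to replace invariant measures by stationary ones, for a suitable random walk. The argument is the one used by Hartman and Kalantar to construct $C^*$-simple measures \cite{HK}.

\begin{cor}
There is a probability measure $\nu$ on $\Gamma$, of full support, such that every $\nu$-stationary probability measure on $\sub(G)$ is a convex combination of $\delta_{\{1\}}$ and $\delta_G$.
\end{cor}

\begin{proof}
Let $C_0$ be the space of continuous functions on the compact space $\X=\sub(G)\setminus\{G\}$ that vanish at $\{1\}$, and let $(f_i)_{i\ge1}$ be dense in $C_0$. A probability measure on $\Gamma$ defines an averaging operator on $C_0$ of norm at most $1$. By Theorem \ref{thm-uniform}, some sequence of such operators tends to $0$ strongly.

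Let $T_1$ be the operator of a measure of full support. Choose averaging operators $T_2,T_3,\dots$ inductively so that
\[
\|T_lT_{j_1}\cdots T_{j_k}f_i\|\le1/l\quad\text{whenever $i,j_1,\dots,j_k<l$ and $0\le k\le4^l$.}
\]
Let $\nu$ be the measure corresponding to $T=\sum_{l\ge1}2^{-l}T_l$. For $l>i$, expand $T^{4^l}f_i$. The terms in which all indices are less than $l$ have total weight $(1-2^{1-l})^{4^l}$, which tends to $0$. Every other term has norm at most $1/l$, as one sees by considering its rightmost index that is at least $l$. Hence $\|T^{4^l}f_i\|\to0$. So the restriction to $\X$ of a $\nu$-stationary measure vanishes on $C_0$, and is carried by $\{1\}$.
\end{proof}

\end{document}
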